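\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{parskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\e}{\epsilon}
\newcommand{\av}{\mathrm{av}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\hgt}{hgt}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Sharp asymptotics for finite connections in Gaussian free field percolation in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

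\begin{document}
\maketitle

\begin{abstract}
We study long finite clusters in the excursion set $\{\varphi\geq h\}$ of the Gaussian free field on $\Z^d$, at every non-critical level $h$, subcritical or supercritical. For $d\geq5$ we prove the Ornstein--Zernike law: the probability that $0$ and $x$ lie in a common finite cluster is asymptotic to $A|x|^{-(d-1)/2}e^{-\xi(x)}$, and the probability that a finite cluster reaches a hyperplane at distance $n$ is asymptotic to $\kappa e^{-\zeta n}$. For $d=4$ we prove that this law fails. For almost every level and direction, the latter probability equals $n^{-\lambda+o(1)}e^{-\zeta n}$, where $\lambda$ is an explicit multiple of $(\partial_h\zeta)^2$ that takes arbitrarily large values in both phases. The results rest on an exponential mass gap, which we prove for all $d\geq4$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

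For independent percolation, the probability of a long finite connection is now known precisely throughout the supercritical phase \cite{FH24,AK,FH26}. We take up the same question for level-set percolation of the Gaussian free field, a basic model whose correlations decay only polynomially. Theorem~\ref{t.five} shows that the classical answer survives in dimension at least five. Theorem~\ref{t.four} shows that in dimension four it is altered by a power of the distance, with an exponent that varies with the level.

\subsection{The first main result, on the Ornstein--Zernike law}

Let $d\geq4$, and let $G$ be the Green function of discrete-time simple random walk on $\Z^d$. Under $\PP$, $\varphi$ is the centred Gaussian field with covariance $G$. For $h\in\R$, let $\mathcal C$ be the nearest-neighbour connected component of the origin in $\{\varphi\geq h\}$. There is a finite critical level $h_*$ such that $\mathcal C$ is infinite with positive probability for $h<h_*$ and with probability zero for $h>h_*$ \cite{BLM,RS}. We always suppose that $h\neq h_*$.

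\begin{definition}
For $x\in\Z^d$, $\ell\in\R^d\setminus\{0\}$ and real $n>0$, set
$$
\tau(x)=\PP\big(x\in\mathcal C,\ |\mathcal C|<\infty\big),\qquad
\Theta_n=\PP\big(|\mathcal C|<\infty,\ x\cdot\ell\geq n\text{ for some }x\in\mathcal C\big).
$$
Let $\W$ be the closure of $\{t\in\R^d:\sum_x\tau(x)e^{t\cdot x}<\infty\}$, and put
$$
\xi(x)=\sup_{t\in\W}t\cdot x,\qquad \zeta=\zeta(h,\ell)=\sup\{s:s\ell\in\W\}.
$$
\end{definition}

\begin{theorem}\label{t.five}
Let $d\geq5$ and $h\neq h_*$.
\begin{enumerate}
\item The norm $\xi$ is differentiable away from the origin, and $\partial\W$ is $C^1$. For each unit vector $u$ there exists $A(u)\in(0,\infty)$ such that
\begin{equation}\label{e.oz}
\tau(x)\sim A(u)\,|x|^{-(d-1)/2}e^{-\xi(x)}
\end{equation}
as $x\to\infty$ at bounded distance from the ray $\R_+u$.
\item For each $\ell$ there exists $\kappa\in(0,\infty)$ such that $\Theta_n\sim\kappa e^{-\zeta n}$ as $n\to\infty$ through the closed subgroup of $\R$ generated by the coordinates of $\ell$.
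\end{enumerate}
\end{theorem}

\subsection{The second main result, on the anomalous exponent in dimension four}

\begin{theorem}\label{t.four}
Let $d=4$.
\begin{enumerate}
\item For every $h\neq h_*$ and every $\ell$, we have $\Theta_n=n^{O(1)}e^{-\zeta n}$.
\item The function $\zeta$ is locally Lipschitz on $\{h\neq h_*,\ \ell\neq0\}$. Wherever it is differentiable, and hence for almost every $(h,\ell)$,
$$
\Theta_n=n^{-\lambda+o(1)}e^{-\zeta n},\qquad\text{where}\qquad
\lambda=\frac{2}{\pi^2}\bigg(\frac{\zeta\,\partial_h\zeta}{|\nabla_\ell\zeta|}\bigg)^{2}.
$$
\item For each $T>0$, the set $\{(h,\ell):\lambda>T\}$ has positive measure in each of the phases $h<h_*$ and $h>h_*$.
\end{enumerate}
\end{theorem}

The vector $v=-\nabla_\ell\zeta/\zeta$ is the mean displacement of the long cluster per unit increase of $x\cdot\ell$, and it satisfies $v\cdot\ell=1$. The number $q=\partial_h\zeta$ is the corresponding density of the electrostatic charge that the cluster carries. In these terms
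\begin{equation}\label{e.lambda}
\lambda=2\pi^{-2}q^2|v|^{-2}.
\end{equation}
Purely exponential point-to-plane decay thus fails whenever $q\neq0$. Along $\R_+v$ we also have $\tau(x)\leq\Theta_{x\cdot\ell}=|x|^{-\lambda+o(1)}e^{-\xi(x)}$, so that \eqref{e.oz} is false once $\lambda>3/2$. We expect the exact exponent for $\tau$ to be $3/2+\lambda$, but do not prove this. Nor do we address the uniformity in $u$ of \eqref{e.oz}.

\subsection{The basics}

By scaling and lattice symmetry we may suppose that $1=\ell_1\geq\ell_i\geq0$ for all $i$. The \emph{height} of $x$ is $x\cdot\ell$. An edge changes height by at most one, and an edge parallel to $e_1$ by exactly one. Positive constants $c$ and $C$ may depend on $d$, $h$ and $\ell$.

Let $S\subset\Z^d$ be finite. We write $S_I$ for the set of its points with height in $I\subseteq\R$, and $\hgt(S)$ for the difference between its greatest and least heights. Its outer vertex boundary is $\partial S$, and $\overline S=S\cup\partial S$. The \emph{weight} of $S$ is
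$$
w(S)=\PP(E_S),\qquad E_S=\{\varphi\geq h\text{ on }S,\ \varphi<h\text{ on }\partial S\}.
$$
Thus $w(S)=\PP(\mathcal C=S)$ when $S$ is connected and contains $0$. A \emph{shape} is a finite connected set considered up to translation.

Let $P_x$ be the law of the random walk, $T_S$ the hitting time of $S$, and $g_S(x)=P_x(T_S<\infty)$. Let $\Delta f=f^\av-f$, where $f^\av(z)$ is the average of $f$ over the neighbours of $z$, and let $\mathcal E(f,g)=\langle f,-\Delta g\rangle$ be the Dirichlet form. The capacity $\capa(S)=\mathcal E(g_S,g_S)$ is the least energy of a function that equals one on $S$ and vanishes at infinity. It is monotone and subadditive. The following standard bounds are consequences of $G(0,x)\asymp(1+|x|)^{2-d}$ and $d\geq4$ (see \cite{LL}):
\begin{equation}\label{e.cap}
\begin{gathered}
\capa(S)\leq|S|\leq C\capa(S)^2,\qquad g_S(x)\leq C\capa(S)\,(1+\operatorname{dist}(x,S))^{2-d},\\
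\operatorname{diam}(S)\leq C\capa(S)\quad\text{if $S$ is connected.}
\end{gathered}
\end{equation}

Our one input about the phases of the model is a theorem of Panagiotis and Severo \cite{PS}, which builds on \cite{DGRS}. It states that, for $d\geq3$ and $h\neq h_*$, there are $c,C>0$ such that
\begin{equation}\label{e.ps}
\PP\big(|\mathcal C|<\infty,\ \capa(\mathcal C)\geq N\big)\leq Ce^{-cN}\qquad\text{for all }N\geq1.
\end{equation}
The same bound then holds for the total weight of the shapes of capacity at least $N$. We record some first properties of $\zeta$, to be proved in Section~\ref{s.rate}.

\begin{proposition}\label{p.zeta}
\leavevmode
\begin{enumerate}
\item The set $\W$ is compact and convex, with $0$ in its interior. The sum over shapes $\sum_Sw(S)e^{s\hgt(S)}$ is finite for $s<\zeta$ and infinite for $s>\zeta$.
\item The function $\zeta$ is locally Lipschitz. For $|h|$ large, $\zeta(h,\ell)\geq c(d)h^2/|\ell|$.
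\item The \emph{charge} $Q(S)=-\partial_h\log w(S)$ satisfies, for all $\eta\in\R$,
$$
w_{h+\eta}(S)\geq w_h(S)\exp\{-\eta Q(S)-C\eta^2\capa(S)\}.
$$
\end{enumerate}
\end{proposition}

\subsection{Renewal and the mass gap}

\begin{definition}
A point $y\in S$ of height $s$ is a \emph{pinch point} of $S$ if $S_{(s-1,s+1)}=\{y\}$. It is a \emph{$K$-renewal point} if, in addition,
$$
\capa(S_{(s,s+r]})\leq Kr\quad\text{and}\quad\capa(S_{[s-r,s)})\leq Kr\qquad\text{for all }r>0.
$$
\end{definition}

\begin{theorem}[Mass gap]\label{t.gap}
Let $d\geq4$ and $h\neq h_*$. There exist $K\geq3$ and $\delta,c,C>0$ such that, for $n\in\mathbb N$, the shapes with $\hgt(S)\in[n,n+1)$ that have fewer than $\delta n$ $K$-renewal points have total weight at most $Ce^{-(\zeta+c)n}$.
\end{theorem}

\subsection{Review of and comparison with prior work}

Non-perturbative Ornstein--Zernike theory was developed for subcritical percolation in \cite{CCC,CI}, and for Ising and random-cluster models in \cite{CIV03,CIV08}. Finite connections in the supercritical phase are harder, because they are not monotone events. The planar case is treated in \cite{CIL}, and that of high density in \cite{CG}. For every $p>p_c$ and $d\geq3$, Fribergh and Hammond \cite{FH24} found the point-to-plane asymptotic. Aoun and Khettabi \cite{AK} then obtained the point-to-point asymptotic, and Fribergh and Hammond \cite{FH26} proved the exponential mass gap. All of these works concern models that are independent or mix exponentially fast.

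For the free field, Goswami, Rodriguez and Severo \cite{GRS} showed that in $d=3$ a finite cluster has radius at least $n$ with probability $\exp\{-(\frac\pi6+o(1))(h-h_*)^2n/\log n\}$. For $d\geq4$ they placed this probability between two exponentials; see also \cite{PR}. To our knowledge no prefactor had been identified in either phase, and for $h<h_*$ the existence of the exponential rate was not known.

We borrow several ideas. Strings and sausages come from \cite{FH24}, as does the argument that abundant renewal forces the tilted step measure to be a probability measure of finite mean. Cutting a cluster where an a priori bound shows it to be thin is a feature of both \cite{FH24} and \cite{AK}. Pinch points are produced by an argument in the manner of Kesten's pattern theorem \cite{Kesten}. The use of random bonds to turn a process with memory into an exact renewal process has precedents in \cite{CFF,OV,MV}. The power-law correction in dimension four is of the kind familiar for a particle coupled to a massless field \cite{Schroer}.

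The main new ingredient is a set of deterministic estimates. They bound the interaction between two parts of an arbitrary cluster by the effective conductance between those parts, and they identify its leading term as a Coulomb energy. We combine them with a notion of renewal phrased in terms of capacity. The slide resampling of \cite{FH24,FH26} is not used.

\subsection{Structure of the paper}

Section~\ref{s.asymp} derives Theorems~\ref{t.five} and~\ref{t.four} from the mass gap and from two statements about interaction, Propositions~\ref{p.int} and~\ref{p.typical}. Section~\ref{s.tools} gives an overview, develops the Gaussian tools, and proves these two propositions and Proposition~\ref{p.zeta}. Section~\ref{s.gap} proves Theorem~\ref{t.gap}. The last two sections use only definitions from Section~\ref{s.asymp}.

\section{Asymptotic connection probabilities via the mass gap}\label{s.asymp}

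We fix $K$ and $\delta$ as in Theorem~\ref{t.gap}, and speak simply of renewal points.

\subsection{Strings and their interaction}

\begin{definition}
A \emph{marked set} is a pair $\gamma=(S,x)$, with $S$ finite and connected and $0,x\in S$. We write $X=x$, $H=\hgt(S)$ and $\hat w(\gamma)=e^{\zeta x\cdot\ell}w(S)$. A \emph{junction} is a renewal point of $S$ with height in $[1,x\cdot\ell-1]$. A marked set without junctions is \emph{irreducible}.

Suppose that $x\cdot\ell\geq1$. Then $\gamma$ is \emph{top-closed} if $x$ is both a renewal point and the highest point of $S$. It is \emph{bottom-closed} if $0$ is both a renewal point and the lowest point. A \emph{string} is both top- and bottom-closed, and a \emph{sausage} is an irreducible string.
\end{definition}

Note that $e^{\zeta x\cdot\ell}\tau(x)=\sum_S\hat w(S,x)$. A string has capacity at most $KH+1$, so that $|X|\leq CH$.

Set $(S,x)\circ(S',x')=(S\cup(x+S'),x+x')$. If $A$ is top-closed and $B$ is bottom-closed, then the junctions of $A\circ B$ are their meeting point, the junctions of $A$ and the junctions of $B$. Indeed, capacity is monotone and subadditive, and the bounds $Kr$ add up across the meeting point. Conversely, a marked set splits in this way at each of its junctions. So every marked set is uniquely a concatenation $\gamma_0\circ\cdots\circ\gamma_k$ of irreducible pieces, of which the inner ones are sausages.

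For $A$ top-closed and $B$ bottom-closed, and for real intervals $I$ and $I'$, define
$$
\Int(A,B)=\log\frac{w(A\circ B)}{w(A)\,w(B)},\qquad J(I,I')=\int_I\int_{I'}(1+|s-s'|)^{2-d}\,ds'\,ds.
$$

\begin{proposition}\label{p.int}
\leavevmode
\begin{enumerate}
\item If $d\geq5$, then $|\Int(A,B)|\leq C$. If $d=4$, then $|\Int(A,B)|\leq C\log(2+H(A)\wedge H(B))$.
\item Let $M$ be a string, and let $I_A$ and $I_B$ be the height ranges of $A$ and $B$ in $A\circ M\circ B$. Then $|\Int(A,M\circ B)-\Int(A,M)|\leq CJ(I_A,I_B)$.
\end{enumerate}
\end{proposition}

In particular, when $k\geq1$ and $M=\gamma_1\circ\cdots\circ\gamma_{k-1}$ (with $\hat w(M)=1$ if $k=1$),
\begin{equation}\label{e.ends}
\hat w(\gamma_0\circ M\circ\gamma_k)\leq C\big(H(\gamma_0)H(\gamma_k)\big)^C\,\hat w(\gamma_0)\,\hat w(M)\,\hat w(\gamma_k).
\end{equation}

Call a marked set \emph{sparse} if it has at most $\delta H/2$ junctions. Irreducible marked sets are sparse.

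\begin{lemma}\label{l.sparse}
\leavevmode
\begin{enumerate}
\item For some $c>0$, the sum of $\hat w\,e^{c\capa(S)}$ over sparse marked sets is finite.
\item The sum of $\hat w\,e^{\eta H}$ over strings is finite for $\eta<0$ and infinite for $\eta>0$.
\end{enumerate}
\end{lemma}
{\bf Proof: (1).} A shape gives rise to at most $C\capa(S)^4$ marked sets. By \eqref{e.ps}, those with $\capa(S)>C_1(1+H)$ make a finite contribution if $C_1$ is large and $c$ is small. Among the rest, those with $X\cdot\ell\leq(1-\delta/4)H$ make a finite contribution, for small $c$, by Proposition~\ref{p.zeta}(1). Renewal heights differ by at least one, so the remaining sparse sets have at most $3\delta H/4+4$ renewal points. Theorem~\ref{t.gap} applies to them.

{\bf (2).} Finiteness is due to Proposition~\ref{p.zeta}(1). Were the sum finite for some $\eta>0$, the first part and \eqref{e.ends} would show that $\sum_x\tau(x)e^{s x\cdot\ell}<\infty$ for some $s>\zeta$. \qed

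By \eqref{e.cap}, the factor $e^{c\capa(S)}$ also controls exponential moments of $H$ and $|X|$.

\subsection{Deriving Theorem~\ref{t.five}}

In this subsection $d\geq5$.

\subsubsection{An exact renewal structure}

Let $\gamma=\gamma_0\circ\cdots\circ\gamma_k$ be the irreducible decomposition of a marked set, and let $I_i$ be the height range of $\gamma_i$. For $i<j$ set
$$
U_{ij}=\Int(\gamma_i,\gamma_{i+1}\circ\cdots\circ\gamma_j)-\Int(\gamma_i,\gamma_{i+1}\circ\cdots\circ\gamma_{j-1}),
$$
where the second term is absent if $j=i+1$. Then $\log\hat w(\gamma)=\sum_i\log\hat w(\gamma_i)+\sum_{i<j}U_{ij}$. By Proposition~\ref{p.int}, there is a constant $C_0$ such that
$$
V_{ij}:=U_{ij}+C_0J(I_i,I_j)\quad\text{satisfies}\quad 0<V_{ij}<2C_0J(I_i,I_j).
$$
Let $\Psi(H)=-\frac{C_0}{d-3}\int_0^H(1+s)^{3-d}ds$, which has a finite limit as $H\to\infty$. The intervals $I_i$ tile an interval of length $H(\gamma)$, so that $C_0\sum_{i<j}J(I_i,I_j)=\Psi(H(\gamma))-\sum_i\Psi(H(\gamma_i))$. Hence the weight $W=e^{\Psi(H)}\hat w$, which is comparable to $\hat w$, satisfies
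$$
W(\gamma)=\prod_iW(\gamma_i)\prod_{i<j}e^{V_{ij}}.
$$

We decorate $\gamma$ by joining each pair $i<j$ with a \emph{bond}, independently with probability $1-e^{-V_{ij}}$. A decorated set is given weight $W(\gamma)$ times the probability of its decoration. This equals $\prod_iW(\gamma_i)\prod_{\text{bonds}}(e^{V_{ij}}-1)$. A junction is \emph{free} if no bond straddles it, and a decorated set with no free junction is a \emph{link}. Since $V_{ij}$ depends only on $\gamma_i,\dots,\gamma_j$, the decorated weight factorizes over links.

Let $f$, $f_-$ and $f_+$ be the weight measures on links that are respectively strings, top-closed and bottom-closed. We use the same letters for their images under $X$. The decorated sets with $X=x$ and with $k+1$ free junctions then have total weight $f_-*f^{*k}*f_+(x)$.

Let $R\geq1$ be an integer. A bond is \emph{long} if the gap between $I_i$ and $I_j$ is at least $R$, and \emph{short} otherwise. Let $W_R(\gamma)$ be the total weight of the decorations of $\gamma$ with no long bond.

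\begin{lemma}\label{l.bonds}
There exists $\beta>0$ such that the following hold for every marked set.
\begin{enumerate}
\item Each junction is free with probability at least $\beta$.
\item $W_R\leq W\leq\exp\{CHR^{3-d}\}\,W_R$.
\item Given any $N$ junctions, the probability that fewer than $\beta N/2$ of them are straddled by no short bond is at most $e^{-cN/R}$.
\end{enumerate}
\end{lemma}
{\bf Proof.} The first part holds because $J((-\infty,0],[0,\infty))<\infty$. The second holds because the sum of $V_{ij}$ over long pairs is at most $CHR^{3-d}$. For the third, sort the junctions into $R$ classes by their rank modulo $R$. No short bond straddles two members of one class, so the events concerned are independent within each class. Hoeffding's lemma and H\"older's inequality give the bound. \qed

\begin{proposition}\label{p.prob}
The measure $f$ is a probability measure, and $f(H\geq m)\leq Cm^{-9/5}$. The measures $f_\pm$ are finite.
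\end{proposition}
{\bf Proof.} If $f$ had mass greater than one, the sum of $We^{-\eta H}$ over strings would diverge for small $\eta>0$, contrary to Lemma~\ref{l.sparse}(2). So the mass is at most one.

Consider the strings with $H\in[m,m+1)$. The sparse ones have exponentially small total weight. By Lemma~\ref{l.bonds}(1), each of the others has at least $\beta\delta m/4$ free junctions with probability at least $\beta/2$. So their total weight is at most
$$
Ce^{-cm}+C\sum_{k\geq\beta\delta m/4}f^{*k}(H\leq m+1).
$$
If $f$ were defective, or if $f(H)=\infty$, this would be exponentially small in $m$, again contrary to Lemma~\ref{l.sparse}(2). Thus $f$ is a probability measure under which $H$ has finite mean.

Since $H\geq1$, the renewal measure of $f$ gives mass at most one to each height window $[m,m+1)$. Since $f(H)<\infty$, there is an $m_0$ such that it gives mass at least $1/2$ to each window $[m,m+m_0)$, $m\geq0$. By \eqref{e.ends} and Lemma~\ref{l.sparse}(1),
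\begin{equation}\label{e.bounded}
\text{the marked sets with $X\cdot\ell\in[m,m+1)$ have total weight at most $C$.}
\end{equation}
Extend each top-closed link with $X\cdot\ell\leq m$ by further links, so as to end in the window $[m+1,m+1+m_0)$. Then \eqref{e.bounded} gives $f_-(X\cdot\ell\leq m)\leq C$ for all $m$. So $f_-$ is finite, and likewise $f_+$.

For the tail bound, let $\omega$ be the total weight of the decorated strings with $H\in[6m,6m+m_0)$ that have no free junction with height in $(m,2m)$. One such string results when a link with $H\in[2m,4m)$ begins at height at most $m$. Hence $\omega\geq cm\,f(2m\leq H<4m)$.

To bound $\omega$ from above, suppose first that the string has fewer than $\delta m/2$ junctions in $(m,2m)$. Then the shortest substring spanning this window is sparse, and Proposition~\ref{p.int}(1) shows that this case contributes at most $Ce^{-cm}$. In the other case take $R=\lceil m^{9/10}\rceil$. The probability that a long bond straddles some junction in the window is at most $C\int_R^\infty(m+r)r^{2-d}dr\leq Cm^{-4/5}$. The probability that short bonds straddle all of them is at most $e^{-cm/R}$. So $\omega\leq Cm^{-4/5}$, and the tail bound follows. \qed

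\subsubsection{Transverse fluctuations}

Set $v=f(X)/f(H)$ and $Y=X-Hv$. Then $f(Y)=0$ and $|Y|\leq CH$.

\begin{lemma}\label{l.var}
We have $f(|Y|^2)<\infty$. Every outward normal to $\W$ at $\zeta\ell$ is a multiple of $v$.
\end{lemma}
{\bf Proof.} Let $M$ be large, $|\theta|\leq1/M$ and $R=\lceil M^{10/11}\rceil$. Let $f_R$ be the restriction of $f$ to links with no long bond. Lemmas~\ref{l.sparse}(1) and~\ref{l.bonds}(3) give $f_R(j\leq H<j+1)\leq Ce^{-cj/R}$, whence $f_R(e^{\theta\cdot Y};H>M)\leq M^{-9/5}$. By Proposition~\ref{p.prob} and $f(Y)=0$,
$$
f(e^{\theta\cdot Y};H\leq M)\leq1+CM^{-1}f(H;H>M)+CM^{-2}f(H^2;H\leq M)\leq1+CM^{-9/5}.
$$
So $f_R(e^{\theta\cdot Y})\leq1+CM^{-9/5}$. Since $R^{3-d}\leq M^{-9/5}$, Lemma~\ref{l.bonds}(2) yields
\begin{equation}\label{e.mgf}
\sum_{\text{strings}:\,H\in[m,m+1)}We^{\theta\cdot Y}\leq(m+1)\exp\{CmM^{-9/5}\}.
\end{equation}
With $M=m^{5/9}$, we see that the strings in this sum with $|Y|\geq m^{2/3}$ have weight at most $Cm\exp\{-cm^{1/9}\}$. Thus $f(|Y|^2)\leq f(H^{4/3})+C<\infty$.

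Now let $\theta$ be small and orthogonal to $v$, so that $\theta\cdot Y=\theta\cdot X$, and take $M=1/|\theta|$. By \eqref{e.mgf}, \eqref{e.ends} and Lemma~\ref{l.sparse}(1), the point $\zeta\ell+\theta-C|\theta|^{9/5}\ell$ lies in $\W$. An outward normal at $\zeta\ell$ must therefore be orthogonal to every such $\theta$. \qed

\subsubsection{The local limit}

\begin{lemma}\label{l.llt}
Fix $0<c_1<1/(2f(H))$, and set $\mathcal U_n(y)=\sum_{k\geq c_1n}f^{*k}(y)$. Then $\mathcal U_n(y)\leq Cn^{-(d-1)/2}$ whenever $y\cdot\ell\leq n$. Moreover, $n^{(d-1)/2}\mathcal U_n(y)$ tends to a constant $A_0\in(0,\infty)$ when $n\to\infty$ with $|y-nv|=o(n^{1/2})$.
\end{lemma}
{\bf Proof.} As $V_{ij}>0$, every string underlies some link of positive weight. The paths $(0,e_1)$, $(0,e_1,2e_1)$ and $(0,e_1,e_1+e_i,2e_1+e_i)$, $i\geq2$, are strings. So $f\geq\e_0\pi$ for some $\e_0\in(0,1)$, where $\pi$ is uniform on their $d+1$ endpoints. The differences of these endpoints generate $\Z^d$. Let $\bar\pi$ be the mean of $\pi$, and $p$ the centred Gaussian density with the covariance of $\pi$. The local central limit theorem \cite[Theorem 22.1]{BR} states that
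\begin{equation}\label{e.lclt}
\sup_z\Big(1+\frac{|z-N\bar\pi|^2}{N}\Big)\Big|N^{d/2}\pi^{*N}(z)-p\Big(\frac{z-N\bar\pi}{\sqrt N}\Big)\Big|\to0.
\end{equation}

Generate the $f$-walk by declaring each step to be a $\pi$-step with probability $\e_0$. Let $N_k$ count the $\pi$-steps among the first $k$, and let $m_k$ be the position after $k$ steps when each $\pi$-step is replaced by $\bar\pi$. Only $k\leq n$ can contribute to $\mathcal U_n(y)$, and
$$
\mathcal U_n(y)=\E\sum_{c_1n\leq k\leq n}\pi^{*N_k}(y-m_k+N_k\bar\pi).
$$
Except with exponentially small probability, $N_k\geq cn$ for all these $k$. The heights of the $m_k$ increase by at least one at each step. So \eqref{e.lclt} bounds the sum by
$$
Cn^{-d/2}\sum_k\big(1+|y-m_k|^2/n\big)^{-1}\leq Cn^{-(d-1)/2}.
$$
For the same reason, the terms with $|(y-m_k)\cdot\ell|\geq T\sqrt n$ contribute at most $CT^{-1}n^{-(d-1)/2}$.

Let $\sigma$ be the first $k$ for which $m_k\cdot\ell\geq y\cdot\ell-T\sqrt n$. The walk $m_k$ has mean step $f(X)$, so $\sigma/n\to1/f(H)$ in probability and the overshoot is tight. By Lemma~\ref{l.var} and Anscombe's theorem, $n^{-1/2}(m_\sigma-(m_\sigma\cdot\ell)v)$ converges in law to a centred Gaussian vector $\mathcal G$. By the law of large numbers, uniformly for $0\leq j\leq2T\sqrt n$ and in probability,
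$$
m_{\sigma+j}=m_\sigma+jf(X)+o(\sqrt n),\qquad N_{\sigma+j}=(\e_0/f(H)+o(1))\,n.
$$
The remaining terms thus form a Riemann sum. We apply bounded convergence and then let $T\to\infty$, obtaining $A_0=\E\int_\R p_0(\mathcal G+sf(X))\,ds$. Here $p_0$ is the centred Gaussian density whose covariance is $\e_0/f(H)$ times that of $\pi$. \qed

{\bf Proof of Theorem~\ref{t.five}.} Write $n=x\cdot\ell$ and $\mathcal T(x)=\sum_SW(S,x)$. Since $H\geq n$, we have $e^{\zeta n}\tau(x)\sim e^{-\Psi(\infty)}\mathcal T(x)$.

Marked sets that are sparse, or that have $H>2n$, contribute $O(e^{-cn})$ to $\mathcal T(x)$, by Lemma~\ref{l.sparse}(1) and \eqref{e.ends}. For the others take $R=\lceil n^{2/3}\rceil$, so that $W=(1+o(1))W_R$ by Lemma~\ref{l.bonds}(2). By Lemma~\ref{l.bonds}(3) and \eqref{e.bounded}, their decorations with no long bond and with at most $c_1n+1$ free junctions contribute $O(\exp\{-cn^{1/3}\})$, provided that $c_1$ is small. Therefore
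\begin{equation}\label{e.sandwich}
f_-*\mathcal U_n*f_+(x)\leq\mathcal T(x)\leq(1+o(1))\,f_-*\mathcal U_n*f_+(x)+O\big(e^{-cn^{1/3}}\big).
\end{equation}
The last error term remains valid after summation over $x$ in a unit window of heights.

{\bf (1).} Given $u$, choose $t\in\W$ with $t\cdot u=\xi(u)$, and use the foregoing with $\zeta\ell=t$. Since $u$ is an outward normal at $t$, Lemma~\ref{l.var} shows that $u$ is parallel to $v$. By \eqref{e.sandwich}, Lemma~\ref{l.llt}, the finiteness of $f_\pm$ and dominated convergence,
$$
\tau(x)\sim A(u)\,|x|^{-(d-1)/2}e^{-t\cdot x}
$$
as $x\to\infty$ at bounded distance from $\R_+u$. If $t'$ were another maximizer, then $(t-t')\cdot x$ would converge along such $x$. Comparing $x$ with $x+e_i$ gives $t=t'$. So $\xi$ is differentiable at $u$, and $\xi(x)=t\cdot x+o(1)$ for these $x$. Finally, each point of $\partial\W$ has a unique normal by Lemma~\ref{l.var}, so $\partial\W$ is $C^1$.

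{\bf (2).} The quantity $\Theta_n$ is the sum of $e^{-\zeta x\cdot\ell}\hat w(S,x)$ over the marked sets for which $x\cdot\ell\geq n$ and $x$ is the lexicographically greatest among the highest points of $S$. The last condition concerns only the final link, so \eqref{e.sandwich} holds with $f_+$ restricted accordingly. It also holds with $\sum_{k\geq0}f^{*k}$ in place of $\mathcal U_n$, because the resulting convolution lies between $f_-*\mathcal U_n*f_+$ and $\mathcal T$. The heights of links generate the same group as the coordinates of $\ell$. The key renewal theorem \cite[Chapter XI]{Feller}, applied to $s\mapsto e^{-\zeta s}\mathbf 1_{s\geq0}$, completes the proof. \qed

\subsection{Deriving Theorem~\ref{t.four}}

Now $d=4$. Let $B_m$ denote the total $\hat w$-weight of the strings with $H\in[m,m+1)$.

\begin{lemma}\label{l.concat}
Let $\F$ be a family of strings with $H\in[m,m+1)$. Suppose that $\Int(A_1,A_2\circ\cdots\circ A_k)\geq\log a$ for all $k\geq2$ and $A_1,\dots,A_k\in\F$. Then $\hat w(\F)\leq1/a$. In particular, $B_m\leq Cm^C$.
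\end{lemma}
{\bf Proof.} The concatenation determines the $A_i$, because a window $[m,m+1)$ contains at most one renewal height. By Lemma~\ref{l.sparse}(2), the series $\sum_k(a\,\hat w(\F)e^{-\eta(m+1)})^k$ converges for every $\eta>0$. The last claim follows from Proposition~\ref{p.int}(1). \qed

Suppose that $\zeta$ is differentiable at $(h,\ell)$, and let $v$, $q$ and $\lambda$ be as in \eqref{e.lambda}. Let $\e>0$ be small, let $m$ be large given $\e$, and put $b=(\log m)^9$. A \emph{substring} is the part of a string between two of its renewal points, regarded as a string in its own right.

\begin{definition}
A string is \emph{typical} if $H\leq2m$, each of its sausages has $H\leq(\log m)^2$, and each of its substrings with $H\in[b,3b]$ satisfies
\begin{equation}\label{e.typ}
|X-Hv|\leq\e H\qquad\text{and}\qquad|Q-Hq|\leq\e H.
\end{equation}
\end{definition}

\begin{lemma}\label{l.atyp}
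The atypical strings with $H\leq2m$ have total $\hat w$-weight at most $e^{-c(\log m)^2}$.
\end{lemma}
{\bf Proof.} By Proposition~\ref{p.zeta}(3), the sum over strings of $\hat w\exp\{-\eta(Q-Hq)-\e|\eta|H/2\}$ is at most a constant times
$$
\sum w_{h+\eta}\exp\big\{(\zeta+\eta q+C\eta^2-\e|\eta|/2)H\big\}.
$$
For small $\eta\neq0$ of either sign, the rate in the exponent is less than $\zeta(h+\eta,\ell)$, so the sum is finite. Similarly, let $\e'>0$ and let $\theta\neq0$ be small and orthogonal to $v$. Then $\zeta\ell+\theta-\e'|\theta|\ell$ is interior to $\W$, so the sum of $\hat w\exp\{\theta\cdot(X-Hv)-\e'|\theta|H\}$ is finite. Note that $X-Hv$ is orthogonal to $\ell$, so finitely many such $\theta$ control its norm.

By Markov's inequality, the strings with $H\geq b$ that violate \eqref{e.typ} have weight at most $Ce^{-cb}$. By Lemma~\ref{l.sparse}(1), the sausages with $H>(\log m)^2$ have weight at most $Ce^{-c(\log m)^2}$. Attaching strings of height at most $2m$ at either end multiplies these bounds by at most $m^C$, in view of Proposition~\ref{p.int}(1) and Lemma~\ref{l.concat}. \qed

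The next result, proved in Section~\ref{s.coulomb}, is the source of the exponent $\lambda$. Its constant does not depend on $\e$.

\begin{proposition}\label{p.typical}
If $A$ and $B$ are typical strings with $H\geq m$, then $|\Int(A,B)-\lambda\log m|\leq C\e\log m$.
\end{proposition}

By Proposition~\ref{p.int}(2), this estimate persists when any string is appended to $B$. Indeed, the appended string is at distance at least $m$ from $A$, so the relevant value of $J$ is bounded.

{\bf Proof of Theorem~\ref{t.four}: upper bounds in (1) and (2).} In the differentiable case, apply Lemma~\ref{l.concat} to the typical strings with $H\in[m,m+1)$. With Lemma~\ref{l.atyp}, this gives $B_m\leq m^{-\lambda+C\e}$. In general we have $B_m\leq Cm^C$. Now $\Theta_n\leq\sum_{x\cdot\ell\geq n}\tau(x)$. By \eqref{e.ends} and the exponential moments in Lemma~\ref{l.sparse}(1), either bound on $B_n$ passes to $e^{\zeta n}\Theta_n$, up to a constant factor.

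{\bf Lower bounds in (1) and (2).} Let $\F$ be the set of strings with $H\geq m$ whose last sausage begins below height $m$. Write $H'$ for the height of this sausage, so that $H\leq m+H'$. Lemma~\ref{l.sparse}(1) and Proposition~\ref{p.int}(1) give, with $B_0=1$,
\begin{equation}\label{e.over}
\sum_{\F}\hat w\,e^{cH'}\leq C\sum_{0\leq j<m}B_je^{-c(m-j)}.
\end{equation}
The right-hand side is at most $m^C$ in general, and at most $m^{-\lambda+C\e}$ in the differentiable case.

Every string has the form $A_1\circ\cdots\circ A_k\circ A'$, where $A_i\in\F$ and $A'$ is absent or has height less than $m$. Define $\phi=m^{\lambda+C\e}\hat w$ on the typical members of $\F$, and $\phi=(mH)^C\hat w$ on the others. For part (1), we regard every member as atypical. Consider the interaction of $A_i$ with all that follows it. When $A_i$ and $A_{i+1}$ are both typical we bound it by Proposition~\ref{p.typical}, and otherwise by Proposition~\ref{p.int}(1). This gives
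$$
\hat w(A_1\circ\cdots\circ A_k\circ A')\leq m^C\,\hat w(A')\prod_i\phi(A_i).
$$
If $\phi(\F)<1$, then \eqref{e.over} shows that $\sum_\F\phi\,e^{\eta H}<1$ for some $\eta>0$, which contradicts Lemma~\ref{l.sparse}(2). So $\phi(\F)\geq1$.

For part (1), by \eqref{e.over} the members with $H'\geq C'\log m$ contribute at most $1/2$ to $\phi(\F)$ if $C'$ is large. So the strings with $H\in[m,m+C'\log m]$ have $\hat w$-weight at least $m^{-C}$, and $\Theta_m\geq m^{-C}e^{-\zeta m}$.

For part (2), the atypical members contribute $o(1)$ to $\phi(\F)$, by Lemma~\ref{l.atyp} and \eqref{e.over}. By \eqref{e.over} again, so do the typical members with $H'\geq C'\e\log m$, if $C'$ is large. So the strings with $H\in[m,m+C'\e\log m]$ have $\hat w$-weight at least $\frac12m^{-\lambda-C\e}$, and $\Theta_m\geq m^{-\lambda-C\e}e^{-\zeta m}$. Since $\e$ is arbitrary, the formula in (2) follows. The remaining claims there are due to Proposition~\ref{p.zeta}(2) and Rademacher's theorem.

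{\bf (3).} Take $|\ell|=1$. Being convex and having the symmetries of the lattice, $\W$ lies between two balls about $0$ whose radii have a ratio bounded in terms of $d$. Since $\xi(v)=\zeta$, we find that $|v|\leq C(d)$. By Proposition~\ref{p.zeta}(2), $|\partial_h\zeta|$ is essentially unbounded as $h\to\infty$ and as $h\to-\infty$. The claim follows from \eqref{e.lambda} and Fubini's theorem. \qed

\section{Heuristics and Gaussian tools}\label{s.tools}

\subsection{The cluster as a charged wire}

The event $E_S$ is convex, and conditioning on it shifts the mean of the field by the potential of a charge carried on $\overline S$. Inside a thick cluster this mean may be large. On $\partial S$, however, it is bounded, whatever the set $S$. Seen from outside, $S$ is therefore a conductor held at a bounded potential, and two parts of it interact through their effective conductance.

If capacity grows linearly on both sides of a cut, the conductance across the cut is of order $\iint(1+s+s')^{2-d}\,ds\,ds'$. This is bounded for $d\geq5$ and logarithmic for $d=4$. In the latter case, two wires of length $m$ with charge density $q$, placed end to end, gain $\lambda\log m$ in log-probability. So $B_{2m}\approx m^\lambda B_m^2$, which leads to $B_m\approx m^{-\lambda}$. In either case a cut is cheap in comparison with the exponential cost of a second strand, and this is what yields the mass gap.

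\subsection{The conditioned field}

A \emph{constrained field} is $\varphi$ conditioned to take given values at finitely many sites and to lie in given half-lines at finitely many others. Such a field satisfies the FKG inequality. By the Brascamp--Lieb inequality \cite[Theorem 5.1]{BL}, the centred absolute moments of any linear functional of it are at most those for the free field. Given all other values, $\varphi_z$ at an unpinned site is a normal variable of mean $\varphi^\av_z$ and variance one, conditioned on the constraint at $z$. Its conditional mean is an increasing and $1$-Lipschitz function of $\varphi_z^\av$, and its conditional variance is at most one.

\begin{lemma}\label{l.infl}
Let $\varphi$ and $\varphi'$ be independent constrained fields that are pinned only within a finite set $D$, and that have the same constraints off $D$. Then, for every $z$,
$$
|\E\varphi_z-\E\varphi'_z|\leq\sum_{y\in D}P_z(\text{the walk enters $D$ at $y$})\ \E|\varphi_y-\varphi'_y|.
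$$
\end{lemma}
{\bf Proof.} By the Markov property we may suppose that the fields are pinned throughout $D$. For such a field and $y'\notin D$, set $k(z)=\Cov(\varphi_z,\varphi_{y'})$, which is non-negative by FKG. The difference between $\varphi_z^\av$ and the conditional mean of $\varphi_z$ is increasing, so FKG also gives $k(z)\leq k^\av(z)+\mathbf 1_{z=y'}$ off $D$. Since $k$ vanishes on $D$ and at infinity, it is at most the Green function of the walk killed on $D$. The derivative of $\E\varphi_z$ in the value pinned at $y$ equals $\frac1{2d}\sum_{y'\sim y,\,y'\notin D}\Cov(\varphi_z,\varphi_{y'})$. It therefore lies between zero and the probability of entering $D$ at $y$. \qed

Write $\E_S$ for expectation given $E_S$, and set $u_S=\E_S\varphi$ and $\rho_S=-\Delta u_S$. The function $\rho_S$ is supported on $\overline S$, and $u_S=G\rho_S$.

\begin{lemma}\label{l.moment}
Let $S$ be any finite set. If $z\notin S$, then $\E_S\varphi_z^2\leq C$. If $z\in S$ has height $s$, then $\E_S\varphi_z^2\leq C|S_{(s-1,s+1)}|^2$. The constant is locally uniform in $h\in\R$.
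\end{lemma}
{\bf Proof.} Variances are bounded, so we need only bound $u=u_S$. Let $\mathsf m(s)$ be the mean of a standard normal variable conditioned to exceed $s$. Then $\mathsf m(s)\leq1+s_+$, and $\mathsf m(s)\leq Ce^{-s^2/2}$ for $s\leq0$.

The function $u$ is at least $h$ on $S$, at most $h$ on $\partial S$, harmonic off $\overline S$, and vanishes at infinity. So $u\leq h_+$ off $S$. Suppose that $\min u=-a<\min(0,h)$. This minimum is attained at some $z\in\partial S$. As $z$ has a neighbour in $S$, we have $u^\av(z)\geq-a+(a+h)/(2d)$. But
$$
-a=\E_S\big[\varphi^\av_z-\mathsf m(\varphi^\av_z-h)\big]\geq\E_S\min(\varphi_z^\av,h)-1\geq\min(u^\av(z),h)-C.
$$
Hence $a\leq C$. This bounds $u$ from below everywhere, and proves the first claim.

For $z\in S$ we have $\rho_S(z)=\E_S\,\mathsf m(h-\varphi^\av_z)$. Since $u^\av\geq-C$, this is at most $C$, so $u^\av(z)\geq u(z)-C$. The moment bounds on $\varphi_z^\av-u^\av(z)$ then give
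$$
\rho_S(z)\leq C_1\big(1+(u(z)-h)_+\big)^{-4}\qquad\text{for }z\in S.
$$
Fix $s$, write $r(z)=|z\cdot\ell-s|$, and for large $a$ consider the barrier
$$
\psi(z)=h_++a\sqrt{1+r(z)}+2a\sum_{y\in S_{(s-1,s+1)}}G(z,y).
$$
On $S$ we have $-\Delta\psi\geq ca(1+r)^{-3/2}$. This is due to concavity where $r\geq1$, and to the last term where $r<1$. Suppose that $u-\psi$ has a positive maximum. It is attained at a point of $S$, where
$$
ca(1+r)^{-3/2}\leq-\Delta\psi\leq\rho_S\leq C_1a^{-4}(1+r)^{-2}.
$$
This is false for large $a$. So $u\leq\psi$, which proves the second claim. \qed

\begin{lemma}\label{l.surgery}
Suppose that $|S\triangle S'|\leq k$, and that at most $k$ points of $S$ have height within three of that of any given point of $S\triangle S'$. Then $w(S')\geq c(k)w(S)$.
\end{lemma}
{\bf Proof.} The constraints for $S$ and $S'$ agree off $D=\overline{S\triangle S'}$. By Lemma~\ref{l.moment}, with probability at least $1/2$ given $E_S$, we have $|\varphi|\leq C(k)$ on $\partial D$. Given any values off $D$ that obey this bound, the free field meets the constraints of $S'$ on $D$ with probability at least $c(k)$. \qed

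\subsection{Interaction and conductance}

Let $A$ and $B$ be disjoint finite sets. For $x,y\in A\cup B$, let $\cc(x,y)$ be the probability that the walk from $y$ first returns to $A\cup B$ at $x$. This kernel is symmetric. The \emph{conductance} $\cc(A,B)=\sum_{x\in A,\,y\in B}\cc(x,y)$ is the sum over $y\in B$ of the probability of reaching $A$ before returning to $B$. It is therefore monotone and subadditive in $A$, and by symmetry also in $B$.

\begin{lemma}\label{l.four}
Let $A_0$, $B_0$ and $M$ be disjoint finite sets such that $A=\overline{A_0}$ and $B=\overline{B_0}$ are disjoint. Suppose that every site of $M$ adjacent to $A_0\cup B_0$ is a pinch point of $M\cup A_0\cup B_0$. Set
$$
\Gamma=\log\frac{w(M\cup A_0\cup B_0)\,w(M)}{w(M\cup A_0)\,w(M\cup B_0)}.
$$
\begin{enumerate}
\item We have $|\Gamma|\leq C\,\cc(A,B)$.
\item If $M=\emptyset$, then $|\Gamma-\langle\rho_{A_0},G\rho_{B_0}\rangle|\leq C\,\mathrm{Err}$, where
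$$
\mathrm{Err}=\sum_{x\in A,\,y\in B}\cc(x,y)\big(g_B(x)+g_A(y)\big).
$$
\end{enumerate}
\end{lemma}
{\bf Proof: (1).} For $i,j\in\{0,1\}$, let $S^{ij}$ consist of $M$, together with $A_0$ if $i=1$ and $B_0$ if $j=1$. The constraints of $S^{ij}$ on $A$ depend only on $i$, those on $B$ only on $j$, and the others on neither. The walk enters $A$ and $B$ through $\partial A_0$ and $\partial B_0$. By Lemma~\ref{l.moment}, the field has bounded second moments on these two sets under all four laws $\E_{S^{ij}}$. In the sums below, $x$ runs over $\partial A_0$ and $y$ over $\partial B_0$.

Let $F^i$ be the event that the constraints of $S^{ij}$ hold off $B$. For $\eta\in\R^B$, let $u^{i,\eta}$ be the mean of the field given $F^i$ and $\varphi_B=\eta$, and set
$$
L(\eta)=\log\PP(F^1\mid\varphi_B=\eta)-\log\PP(F^0\mid\varphi_B=\eta).
$$
The ratio $w(S^{1j})/w(S^{0j})$ equals $\E_{S^{0j}}e^{L(\varphi_B)}$, and its reciprocal equals $\E_{S^{1j}}e^{-L(\varphi_B)}$. By Jensen's inequality,
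\begin{equation}\label{e.jensen}
\E_{S^{0j}}L(\varphi_B)\leq\log\frac{w(S^{1j})}{w(S^{0j})}\leq\E_{S^{1j}}L(\varphi_B).
\end{equation}
Differentiating the Gaussian density gives
\begin{equation}\label{e.deriv}
\partial_yL(\eta)=\frac1{2d}\sum_{z\sim y,\,z\notin B}\big(u^{1,\eta}(z)-u^{0,\eta}(z)\big).
\end{equation}
Let $\eta^*(x)=\sum_yP_x(\text{the walk enters $B$ at $y$})\,|\eta_y|$. Lemma~\ref{l.infl} with $D=B$ shows that
\begin{equation}\label{e.pin}
|u^{i,\eta}(x)-u_{S^{i0}}(x)|\leq\eta^*(x)+Cg_B(x).
\end{equation}
So $|\varphi_x|$ has mean at most $C+\eta^*(x)$ given $F^i$ and $\varphi_B=\eta$. Lemma~\ref{l.infl} with $D=A\cup B$, applied in \eqref{e.deriv}, now gives $|\partial_yL(\eta)|\leq C\sum_x\cc(x,y)(1+\eta^*(x))$. Integrating along a segment,
$$
|L(\eta)-L(0)|\leq C\sum_{x,y}\cc(x,y)\,|\eta_y|\,(1+\eta^*(x)).
$$
At $\eta=\varphi_B$, the right-hand side has mean at most $C\cc(A,B)$ under each of the four laws. By \eqref{e.jensen}, the logarithms there for $j=0$ and $j=1$ both lie within $C\cc(A,B)$ of $L(0)$.

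{\bf (2).} When $M=\emptyset$, the function $u^{1,\eta}-u^{0,\eta}$ is harmonic off $A\cup B$ and vanishes on $B$. So \eqref{e.deriv} equals $\sum_x\cc(x,y)(u^{1,\eta}(x)-u^{0,\eta}(x))$. By \eqref{e.pin},
$$
L(\eta)-L(0)=\sum_{x,y}\cc(x,y)\Big[\eta_y\,u_{A_0}(x)+|\eta_y|\,O\big(\eta^*(x)+g_B(x)\big)\Big].
$$
By Lemma~\ref{l.infl} with $D=A$, the mean $\E_{S^{ij}}\varphi_y$ equals $j\,u_{B_0}(y)+O(g_A(y))$. Thus \eqref{e.jensen} yields
$$
\Gamma=\sum_{x,y}\cc(x,y)\,u_{A_0}(x)\,u_{B_0}(y)+O(\mathrm{Err}).
$$
If $u$ is harmonic off $A\cup B$ and vanishes at infinity, then $-\Delta u(z)=u(z)-\sum_{z'\in A\cup B}\cc(z,z')u(z')$ on $A\cup B$. Sum $u_{B_0}\rho_{A_0}-u_{A_0}\rho_{B_0}$ over $A$, where $\rho_{B_0}$ vanishes, and use the symmetry of $\cc$. We obtain
$$
\langle\rho_{A_0},G\rho_{B_0}\rangle=\sum_{x,y}\cc(x,y)\big(u_{A_0}(x)u_{B_0}(y)-u_{B_0}(x)u_{A_0}(y)\big).
$$
Since $|u_{B_0}(x)|\leq Cg_B(x)$ and $|u_{A_0}(y)|\leq C$, the subtracted sum is $O(\mathrm{Err})$. \qed

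\begin{lemma}\label{l.cond}
Let $K'\geq1$. The constants here may depend on $K'$.
\begin{enumerate}
\item If $A$ and $B$ are at distance $r\geq1$, and one of them has capacity at most $K'r$, then $\cc(A,B)\leq C\capa(A)\capa(B)\,r^{2-d}$.
\item Let $A_0$ and $B_0$ have disjoint closures $A$ and $B$. Suppose that their heights lie in intervals $I$ and $I'$ of length at least one, with $\max I\leq\min I'$. Suppose also that, for all $r\geq1$, the part of $A_0$ within height $r$ of $\max I$ and the part of $B_0$ within height $r$ of $\min I'$ have capacity at most $K'r$. Then $\cc(A,B)\leq CJ(I,I')$ and $\mathrm{Err}\leq C$.
\end{enumerate}
\end{lemma}
{\bf Proof: (1).} Suppose that $\capa(A)\leq K'r$. If $r$ is bounded, then so is $\cc(A,B)\leq|A|$, and the claim holds. Otherwise $a:=\max_Bg_A\leq C\capa(A)r^{2-d}\leq1/2$. Let $g(z)=P_z(T_B<T_A)$. The measure $-\Delta g$ has mass $-\cc(A,B)$ on $A$. On $B$ it is non-negative, with mass at most $\cc(A,B)+\capa(B)$. Since $g$ vanishes on $A$, we have $\langle-\Delta g,g_A\rangle=\langle g,-\Delta g_A\rangle=0$. Therefore $\cc(A,B)\leq a\,(\cc(A,B)+\capa(B))$, as required.

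{\bf (2).} For $i\geq0$, let $A^i$ be the closure of the part of $A_0$ whose height differs from $\max I$ by an amount in $[2^i-1,2^{i+1}-1)$. Define $B^j$ similarly, and let $r_0$ be the gap between $I$ and $I'$. These sets have capacities at most $C2^i$ and $C2^j$, and lie at distance at least $c(r_0+2^i+2^j)$. By the first part,
$$
\cc(A^i,B^j)\leq C\,2^{i+j}(r_0+2^i+2^j)^{2-d}.
$$
The sum over non-empty pairs is at most $CJ(I,I')$. Summing over $j$ alone gives $\cc(A^i,B)\leq C$. By \eqref{e.cap} we also have $g_B\leq C2^{-i}$ on $A^i$. These bounds and their symmetric versions give $\mathrm{Err}\leq C$. \qed

\begin{definition}
A height $s\in\R$ is \emph{$K'$-tame} for $S$ if $\capa(S_{[s-r,s+r]})\leq K'r$ for all $r\geq1$.
\end{definition}

Tameness is inherited by subsets, and the height of a $K$-renewal point is $(2K+1)$-tame.

\begin{lemma}\label{l.cut}
Let $I$ be an interval of length at most $m$, with $m\geq1$. Suppose that each endpoint of $I$ is $K'$-tame for $S$, unless $S$ has no point outside $I$ on that side. Then
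$$
|\log w(S)-\log w(S_I)-\log w(S\setminus S_I)|\leq C(K')\log(2+m).
$$
If $d\geq5$, the logarithm may be omitted.
\end{lemma}
{\bf Proof.} Delete all points whose height is within two of a tame endpoint. By \eqref{e.cap} and Lemma~\ref{l.surgery}, this alters each of the three logarithms by at most $C(K')$. What remains of $S_I$ and of $S\setminus S_I$ have disjoint closures. By Lemma~\ref{l.cond}(2) and subadditivity, the conductance between these closures is at most $CJ([-m,0],[0,\infty))$. Apply Lemma~\ref{l.four}(1) with $M=\emptyset$. \qed

{\bf Proof of Proposition~\ref{p.int}: (1).} Apply Lemma~\ref{l.cut} to $A\circ B$, with $I$ the height range of the shorter of the two. Restore the meeting point to the other by Lemma~\ref{l.surgery}.

{\bf (2).} Let $A_0$ and $B_0$ be the parts of $A\circ M\circ B$ strictly below and above $M$. Their heights differ by at least three, so their closures are disjoint. The only sites of $M$ adjacent to them are its two ends, which are pinch points. The quantity to be bounded is $|\Gamma|$, so Lemmas~\ref{l.four}(1) and~\ref{l.cond}(2) apply. \qed

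\subsection{Deriving Proposition~\ref{p.zeta}}\label{s.rate}

{\bf (1).} Convexity is due to H\"older's inequality. By \eqref{e.cap} and \eqref{e.ps}, $\tau(x)\leq Ce^{-c|x|}$. Building a segment site by site with Lemma~\ref{l.surgery} gives $\tau(ne_1)\geq c^{n+1}$. With lattice symmetry, these bounds prove the claims about $\W$.

By placing a lowest point at the origin, we see that for $s\geq0$ the sum over shapes is at most $\sum_x\tau(x)e^{sx\cdot\ell}$. In the other direction, the latter sum is at most $\sum_S|S|^2w(S)e^{s\hgt(S)}$. By \eqref{e.ps}, the shapes with $\capa(S)>C_1(1+\hgt(S))$ make a finite contribution to it when $C_1$ is large. For the other shapes, $|S|$ is at most polynomial in $\hgt(S)$. So the two sums have the same threshold of convergence.

{\bf (3).} Let $g=g_{\overline S}$. The Cameron--Martin formula gives
$$
w_{h+\eta}(S)=w_h(S)\,\E_S\exp\big\{-\eta\,\mathcal E(g,\varphi)-\eta^2\capa(\overline S)/2\big\}.
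$$
Differentiating at $\eta=0$, we find that
\begin{equation}\label{e.charge}
Q(S)=\mathcal E(g,u_S)=\sum_z\rho_S(z).
\end{equation}
The claim now follows from Jensen's inequality and $\capa(\overline S)\leq C\capa(S)$.

{\bf (2).} The measure $-\Delta g$ has mass $\capa(\overline S)$ and is supported on $\partial S$. By Lemma~\ref{l.moment}, $|Q(S)|\leq C\capa(S)$, locally uniformly in $h$. So a change of $\eta$ in the level alters $\log w(S)$ by at most $C|\eta|\capa(S)$. It follows that \eqref{e.ps} holds uniformly near a given $h\neq h_*$, and that a single $C_1$ serves there in the proof of (1). On the shapes with $\capa(S)\leq C_1(1+\hgt(S))$, the change in $\log w$ is at most $C|\eta|(1+\hgt(S))$. So $\zeta$ is locally Lipschitz in $h$, locally uniformly in $\ell$. Since $1/\zeta$ is a norm in $\ell$, it is locally Lipschitz in the pair.

For the lower bound we use a scheme of the type in \cite{PT}. Set $L_0=1$ and $L_{k+1}=2L_k+\lceil L_k/(k+1)^2\rceil$, so that $L_k\asymp2^k$. Consider a $*$-path stopped on first reaching sup-norm distance $L_{k+1}$ from its start. Follow it from each of its two ends until distance $L_k$ is first reached. The two resulting subpaths are at distance at least $L_k/(k+1)^2$ from each other.

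Iterating from scale $L_N$ and a given starting point, we select $2^N$ points of the path, in one of at most $\prod_{k<N}(CL_{k+1}^d)^{2^{N-k-1}}\leq C^{2^N}$ ways. The sum of $G(y,\cdot)$ over the selected points is at most $C\sum_k2^k(2^k/(k+1)^2)^{2-d}\leq C$ for each selected $y$. So the sum of $\varphi$ over these points has variance at most $C2^N$. Hence, for large $a$, a $*$-path in $\{\varphi\geq a\}$ runs from a given point to distance $n$ with probability at most $e^{-c(d)a^2n}$.

This gives $\tau(x)\leq Ce^{-c(d)h^2|x|}$ for large positive $h$. For large negative $h$, note that the exterior boundary of a finite cluster containing $0$ and $x$ is $*$-connected \cite{Timar} and lies in $\{\varphi<h\}$. It contains a point $je_1$ with $j\geq1$, and has diameter at least $\max(j,|x|_\infty)$. Summing over $j$ gives the same bound on $\tau(x)$. \qed

\subsection{The Coulomb energy of typical strings: deriving Proposition~\ref{p.typical}}\label{s.coulomb}

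Split each of $A$ and $B$ into substrings with $H\in[b,3b]$, which we call \emph{windows}. This is possible because the sausages are short. Put $a=b^3$. In $A\circ B$, remove from each of $A$ and $B$ the windows nearest to the meeting point, up to a total height between $a$ and $a+3b$. Call the remaining strings $A'$ and $B'$. Lemma~\ref{l.cut} and Proposition~\ref{p.int}(1) give
$$
\Int(A,B)=\log\frac{w(A'\cup B')}{w(A')\,w(B')}+O(\log a).
$$
By Lemmas~\ref{l.four}(2) and~\ref{l.cond}(2),
\begin{equation}\label{e.coulomb}
\Int(A,B)=\langle\rho_{A'},G\rho_{B'}\rangle+O(\log\log m).
\end{equation}

Assign each site of $\overline{A'}$ to a window of $A'$ whose height range is nearest to its height. By \eqref{e.cap}, a sausage of $A'$ has at most $C(\log m)^4$ sites. So $\overline{A'}$ has at most $C(\log m)^4$ sites in each unit band of heights, and Lemma~\ref{l.moment} gives $|\rho_{A'}|\leq C(\log m)^4$. The total variation of $\rho_{A'}$ on a window is thus at most $Cb(\log m)^8$.

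Next we find the net charge that $\rho_{A'}$ places on a window $V$. The constraints of $A'$ and $V$ agree off $D=\overline{A'\setminus V}$. The walk enters $D$ at a site that lies outside $A'$ or is an end of $V$, and the field has bounded moments there under both laws. Let $z$ have height in the range of $V$ and at distance $r\geq2$ from the ends of this range. The ends are tame, so a dyadic sum in \eqref{e.cap} gives $g_D(z)\leq C/r$. By Lemma~\ref{l.infl}, $|u_{A'}(z)-u_V(z)|\leq C/r$.

We apply $\Delta$ and sum over the sites of $\overline V$ with $r\geq3$, and we use the crude bound on $\rho$ at the sites nearer the ends. By \eqref{e.charge} and \eqref{e.typ}, the net charge on $V$ is
$$
Q(V)+O\big((\log m)^8\big)=(q+O(\e))\,H(V).
$$
The same holds for the windows of $B'$.

In dimension four, $G(0,x)=2\pi^{-2}|x|^{-2}+O(|x|^{-4})$ \cite[Theorem 4.3.1]{LL}. Consider a window of $A'$ and a window of $B'$ whose lowest points differ in height by $r\geq2a$. Each has diameter at most $Cb$. Moving all of their charge to these lowest points changes \eqref{e.coulomb} by at most $Cbr^{-3}\,b^2(\log m)^{16}$. The sum of these errors over all pairs of windows is at most $Cb(\log m)^{16}/a=o(1)$. Applying \eqref{e.typ} to the intervening windows shows that the two lowest points differ by $rv+O(\e r)$. We conclude that
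$$
\langle\rho_{A'},G\rho_{B'}\rangle=\Big(\frac{2q^2}{\pi^2|v|^2}+O(\e)\Big)\int_a^{H(A)}\!\!\int_a^{H(B)}\frac{ds'\,ds}{(s+s')^2}+O(1).
$$
The integral equals $\log m+O(\log\log m)$. With \eqref{e.coulomb} and \eqref{e.lambda}, this proves the proposition. \qed

\section{Renewal points via slabs and surgery}\label{s.gap}

Here we prove Theorem~\ref{t.gap}, in three steps. We show that most heights are tame, that the cluster is narrow at a positive fraction of heights, and that narrow heights give rise to pinch points.

\subsection{Most heights are tame}

\begin{lemma}\label{l.tame}
For every $\Lambda\geq1$ there exists $K'$ such that, for any finite $S$, at most $\capa(S)/\Lambda$ of the intervals $[j,j+1)$, $j\in\Z$, contain a height that is not $K'$-tame for $S$.
\end{lemma}
{\bf Proof.} Let $g=g_S$, and let $\Pi_j$ be the layer of sites with height in $[j,j+1)$. Let $\mathcal E_j$ be the contribution to $\mathcal E(g,g)$ of the edges that meet $\Pi_j$. Then $\sum_j\mathcal E_j\leq2\capa(S)$. By the Hardy--Littlewood maximal inequality, all but $\capa(S)/\Lambda$ integers $j$ satisfy
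\begin{equation}\label{e.max}
\sum_{|i-j|\leq r}\mathcal E_i\leq C\Lambda r\qquad\text{for all }r\geq1.
\end{equation}

Forgetting the first coordinate identifies $\Pi_i$ with $\Z^{d-1}$. Neighbours in $\Z^{d-1}$ correspond to sites joined by at most two edges, each of which meets $\Pi_i$. So the restriction of $g$ to $\Pi_i$ has energy at most $C\mathcal E_i$ on $\Z^{d-1}$. Since $d-1\geq3$, the Sobolev inequality shows that $g\geq1/2$ at no more than $C\mathcal E_i^{(d-1)/(d-3)}$ sites of $\Pi_i$.

Let $j$ satisfy \eqref{e.max}, and let $s\in[j,j+1)$ and $r\geq1$. By averaging, there are integers $j_-<j<j_+$, at distance between $r+1$ and $4r$ from $j$, with $\mathcal E_{j_\pm}\leq C\Lambda$. Consider the function that equals $(2g-1)_+$ on the layers from $j_-$ to $j_+$ and vanishes elsewhere. It equals one on $S_{[s-r,s+r]}$. Its energy is at most $C\Lambda r$ from the edges within these layers, plus $C(\Lambda)$ from the edges that leave them. \qed

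Henceforth $n$ is large, and each shape with $\hgt(S)\in[n,n+1)$ is placed with its lexicographically least lowest point at the origin. We call a family of such shapes \emph{negligible} if its total weight is at most $Ce^{-(\zeta+c)n}$. By \eqref{e.ps}, there is a constant $C_2$ such that the shapes with $\capa(S)>C_2n$ are negligible. We shall also use the following consequence of Proposition~\ref{p.zeta}(1): for each $\e>0$,
\begin{equation}\label{e.apriori}
\text{the shapes with $\hgt(S)\geq m$ have total weight at most $C_\e e^{-(\zeta-\e)m}$.}
\end{equation}

\subsection{A positive fraction of heights are narrow}

Call an integer $j\in[0,n]$ \emph{$R$-narrow} for $S$ if $S_{[j-7,j+7]}$ has diameter at most $R$.

\begin{proposition}\label{p.narrow}
There exists $L$ such that the shapes with fewer than $n/(4L)$ heights that are $L^2$-narrow are negligible.
\end{proposition}
{\bf Proof.} We may suppose that $\capa(S)\leq C_2n$. Let $\e>0$ be small. By Lemma~\ref{l.tame}, choose $K'$ so that at most $\e n$ integers fail to be $K'$-tame. The integer $L$ will be chosen last. Constants below may depend on $\e$ and $K'$, but not on $L$.

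\emph{Slabs.} Let $s_1$ be the least tame integer that is at least zero, and let $s_{i+1}$ be the least tame integer that is at least $s_i+L$. Let $s_k$ be the last of these that is at most $n$, and put $L_i=s_{i+1}-s_i$. The integers skipped in this construction are not tame. Hence $(k-1)L\geq(1-2\e)n$, and $L_i>2L$ for at most $\e n/L$ indices $i$.

Set $S^i=S_{[s_i,s_{i+1})}$ for $1\leq i<k$. Let $S^0$ and $S^k$ be the remaining parts, below and above. By tameness, $\capa(S^i)\leq K'L_i$ for $1\leq i<k$, so each component of $S^i$ has diameter at most $CL_i$. Removing the slabs one at a time by Lemma~\ref{l.cut} gives
\begin{equation}\label{e.slabs}
w(S)\leq n^C\,w(S^0)\,w(S^k)\prod_{i=1}^{k-1}L_i^C\,w(S^i).
\end{equation}
Call the index $i$ \emph{wide} if $L_i\leq2L$ and the height $s_i+\lfloor L/2\rfloor$ is not $L^2$-narrow. For the shapes under consideration, at least $n/(2L)$ indices are wide.

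\emph{Terminals.} Call the points of $T=\bigcup_iS_{[s_i-1,s_i+1)}$ \emph{terminals}. Each of these $k$ bands contains at most $C$ of them. Since $S$ is connected, every component of every $S^i$ contains a terminal. Join two terminals if they are adjacent or lie in the same component of some $S^i$. The resulting graph on $T$ is connected.

To specify $T$, it is therefore enough to label the terminals in each band, to say which pairs are joined, to give the displacement of each joined pair, and to give the position of one terminal. Joined pairs lie in the same band or in consecutive bands. So, given the $s_i$, there are at most $n^C\prod_iL_i^C$ possibilities for $T$.

\emph{The cost of a slab.} Fix the $s_i$, the set $T$ and the set of wide indices. On the event $E_{S^i}$, the set $S^i$ is the union of the clusters of the terminals in its slab. So the events $E_{S^i}$ are disjoint as $S^i$ runs over its possible values. In particular, the sums of $w(S^0)$ and $w(S^k)$ are at most one.

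For $1\leq i<k$, some component $A_0$ of $S^i$ joins the two bands at the ends of the slab. Thus one of at most $C$ given terminals is the lower end of a finite connection spanning height at least $L_i-2$. The component has at most $CL_i^2$ sites, so \eqref{e.apriori} gives
$$
\sum w(S^i)\leq L_i^Ce^{-(\zeta-\e)L_i}.
$$

Suppose that $i$ is wide. The band around $s_i+\lfloor L/2\rfloor$ then contains a point of $S$ at distance at least $L^2/3$ from $A_0$. Its component $B_0$ in $S^i$ is at distance at least $L^2/4$ from $A_0$. Since $B_0$ contains a terminal, $\hgt(B_0)\geq L/2-10$. Both components have capacity at most $2K'L$, so Lemmas~\ref{l.four}(1) and~\ref{l.cond}(1) give $w(A_0\cup B_0)\leq Cw(A_0)w(B_0)$. Moreover, $E_{S^i}\subseteq E_{A_0\cup B_0}$. Summing over $A_0$ and $B_0$ by \eqref{e.apriori}, we find that
$$
\sum w(S^i)\leq L_i^Ce^{-(\zeta-\e)L_i}\,e^{-\zeta L/3}\qquad\text{when $i$ is wide.}
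$$

\emph{Summation.} Each index $i$ has now contributed a factor $L_i^C$, and it contributes a further factor of two for the choice of whether it is wide. Take $L$ so large that $2L_i^C\leq e^{\e L_i}$ for $L_i\geq L$, and that $\sum_{L'\geq L}e^{-\e L'}\leq1$. Summing \eqref{e.slabs} over all of the data, we bound the total weight by
$$
n^C\exp\big\{-(\zeta-3\e)(1-2\e)n-\zeta n/6\big\}.
$$
The family is thus negligible when $\e$ is small. \qed

\subsection{From narrow heights to renewal points}

{\bf Proof of Theorem~\ref{t.gap}.} Put $R=L^2$. By Proposition~\ref{p.narrow}, outside a negligible family each shape has a set $\mathcal N(S)$ of $N=\lfloor cn\rfloor$ narrow heights in $[15,n-15]$ that are at mutual distance at least $15$.

We describe a surgery at $j\in\mathcal N(S)$. Choose $y\in S$ with height $s\in[j,j+1)$, by some definite rule. Let $D_y$ be the set of sites whose height lies in $(s-3,s+3)$ and whose last $d-1$ coordinates each differ from those of $y$ by at most $R$. This set contains $S_{(s-3,s+3)}$. Replace $S\cap D_y$ by the set consisting of $y$ and all sites of $D_y$ with height outside $(s-1,s+1)$.

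The sites added above $y$ form a connected set that contains $y+e_1$. Every point of $S$ of height at least $s+1$ is joined to this set by a path in $S_{[s+1,\infty)}$. The same holds below $y$. So the new set is connected, and $y$ is a pinch point of it. Its lowest and highest points are unchanged. By Lemma~\ref{l.surgery}, its weight is at least $cw(S)$.

Let $\alpha>0$ be small, and put $a=\lfloor\alpha N\rfloor$. Let $\F$ be the family of shapes as above that have at most $a$ pinch points. For $S\in\F$, perform the surgery at each member of a subset of $\mathcal N(S)$ of size $a$. The resulting shape $S'$ satisfies $w(S')\geq c^aw(S)$. Each surgery affects pinch status only within height four of $y$, so $S'$ has at most $10a$ pinch points. To recover $S$ and the subset from $S'$, it is enough to say which pinch points were the sites $y$, and to give the former contents of the sets $D_y$. There are at most $C^a$ ways to do this. Therefore
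$$
\binom Na\,w(\F)\leq C_3^{\,a}\sum_{S':\,\hgt(S')\geq n}w(S'),
$$
where $C_3$ does not depend on $\alpha$. We have $\binom Na\geq\alpha^{-a}$. Taking $\alpha\leq1/(eC_3)$ and using \eqref{e.apriori} with $\e$ small, we see that $\F$ is negligible.

Outside a negligible family, then, a shape has capacity at most $C_2n$ and has more than $a\geq cn$ pinch points. The heights of these points lie in distinct intervals $[j,j+1)$. By Lemma~\ref{l.tame}, we may choose $K\geq3$, independently of $n$, so that at most $a/2$ of these heights fail to be $K$-tame. A pinch point at a $K$-tame height is a $K$-renewal point. The shape thus has at least $a/2$ such points, and the theorem is proved. \qed

\end{document}
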